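\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Entire nonlocal minimal surfaces with many components\\ and a singular change of topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An entire area-minimizing boundary is connected. We show that the nonlocal
version of this theorem fails for every $s\in(0,1)$: if $n\ge C(s)k^2$, there
are a cone whose link has $k$ components, and a smooth set whose boundary has $k$
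components, which minimize the $s$-perimeter in all of $\R^n$. In particular,
there are minimizing nonlocal catenoids.

In the opposite direction, we prove that the number of components of an entire
minimizer is bounded in terms of $n$ and $s$, and equals one if $n$ is fixed and
$s$ is close to $1$.

Finally, for minimizers in a high-dimensional cylinder whose datum is the
complement of a slab, we show that the topology changes at a single width, where
the minimizer is unique and has a conical singularity.
\end{abstract}

\section{Introduction}

The theory of nonlocal minimal surfaces, which began with~\cite{CRS}, has much in
common with that of area-minimizing boundaries. Both have density estimates, a
monotonicity formula and an improvement of flatness, and in both the local
structure of minimizers is governed by the entire ones, and especially by cones.
It is therefore important to know what entire minimizers can look like.

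The basic topological fact in the classical case is the theorem of Almgren and
De Giorgi, see~\cite[Theorem~1]{BG}: in every dimension, an entire area-minimizing
boundary is connected, and so is its regular part. This underlies the Poincar\'e
and Harnack inequalities of~\cite{BG}. In the same spirit, a smooth link of a
minimal cone is connected when $n\ge4$, see~\cite{Fr}, and a complete stable
two-sided minimal hypersurface has one end, see~\cite{CSZ}.
\medskip

In the nonlocal case, connectedness was studied by Dipierro, Onoue and
Valdinoci~\cite{DOV} in a cylinder, with the complement of a slab as datum. They
found connected minimizers for thin slabs and disconnected ones for thick slabs.
Stable surfaces with many components in a ball are built in~\cite{DDSV}. In these
examples the components are held in place by an exterior datum.

Without a datum, disconnected \emph{stationary} surfaces are known: a two-sheeted
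surface in $\R^3$ and double cones are constructed in~\cite{DPW}, together with a
nonlocal catenoid, and an infinite union of spheres in~\cite{GNT}. The double cones
are stable for $n\ge8$, see~\cite{GQWZ}. Nonflat entire \emph{minimizers} have been
found only very recently: the Simons cone in $\R^8$ and an associated graph,
see~\cite{NP,dPW}, and a Lawson cone in $\R^7$ for small $s$, see~\cite{Pal}. All of
these have connected regular part.
\medskip

Here we show that \emph{entire nonlocal minimizers can have any number of
components}, for every value of the fractional parameter, provided that the
dimension is large. We also show that \emph{the number of components is bounded
when the dimension and the parameter are fixed}, and we describe \emph{how the
topology changes in the problem of~\cite{DOV}} in large dimension.
\medskip

The setting is as follows. Given $s\in(0,1)$, let
\[
L(A,A'):=\int_A\int_{A'}\frac{dx\,dx'}{|x-x'|^{n+s}},\qquad
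P_s(E;\Omega):=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E),
\]
and $P_s(E):=L(E,E^c)$. The set $E$ is $s$-minimal in $\Omega$ if, for each bounded
Lipschitz open set $\Omega'\subset\Omega$, it minimizes $P_s(\cdot\,;\Omega')$ among
the sets which agree with it outside $\Omega'$. When $\Omega=\R^n$ we call it entire.

We write $N:=n-1$ and $x=(y,z)\in\R^N\times\R$, and we refer to $\{y=0\}$ as the
axis. Given $a_1<\dots<a_k$, we consider the cone
\begin{equation}\label{cone}
\cC:=\Big\{(y,z)\ :\ \prod_{i=1}^k\big(z-a_i|y|\big)>0\Big\}.
\end{equation}
Its boundary consists of the $k$ sheets $\{z=a_i|y|\}$, and its link of $k$ disjoint
parallel spheres. Our first result is the following:

\begin{theorem}\label{T1}
For every $s\in(0,1)$ there exists $C>0$, depending only on $s$, such that, if
$k\ge2$ and $n\ge Ck^2$, then some cone of the form~\eqref{cone}, with exactly $k$
sheets, is $s$-minimal in $\R^n$.
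\end{theorem}

The sheets of these cones still meet at the vertex. They can be separated without
losing minimality:

\begin{theorem}\label{T2}
For every $s\in(0,1)$ there exists $C>0$, depending only on $s$, such that, if
$k\ge1$ and $n\ge Ck^2$, then there is an entire $s$-minimal set in $\R^n$ whose
boundary is smooth and has exactly $k$ connected components. Each component is a
hypersurface of revolution diffeomorphic to $S^{n-2}\times\R$.
\end{theorem}

For $k=1$ this is a catenoid which minimizes the $s$-perimeter in every ball,
whereas classical catenoids are unstable in all dimensions. For $k\ge2$, it shows
that neither the Almgren--De Giorgi theorem nor the Poincar\'e inequality
of~\cite{BG} extends to nonlocal minimal surfaces.

The dimension in Theorem~\ref{T2} has to diverge as $k\to\infty$ and, if $k\ge2$,
also as $s\uparrow1$:

\begin{theorem}\label{T3}
Let $n\ge2$ and let $E$ be an entire $s$-minimal set in $\R^n$.
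\begin{itemize}
\item[(i)] The number of components of $\partial E$ is bounded by a constant
depending only on $n$ and $s$.
\item[(ii)] There exists $s_0\in(0,1)$, depending only on $n$, such that for $s>s_0$
the interior of $E$, its exterior and its boundary are connected.
\end{itemize}
\end{theorem}

In particular, for $n\ge8$ fixed and $s$ close to $1$, the stable double cones
mentioned above are not minimizing. Stability is thus not enough for
Theorem~\ref{T1}.
\medskip

We now return to the problem of~\cite{DOV}. Let
\[
\Omega:=\{|y|<1\}\qquad\mbox{and}\qquad E_0:=\{|z|>M\},
\]
and call minimizer of width $M$ any set which is $s$-minimal in $\Omega$ and agrees
with $E_0$ outside $\Omega$. For the classical perimeter, a catenoid with a neck of
definite size jumps to two discs as $M$ grows. In the nonlocal case, in large
dimension, the neck closes up continuously:

\begin{theorem}\label{T4}
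For every $s\in(0,1)$ there exists $C>1$, depending only on $s$, such that for
$n\ge C$ there is $M_*\in[C^{-1}n^{-1/2},Cn^{-1/2}]$ with the following properties.
\begin{itemize}
\item[(i)] If $M<M_*$, every minimizer is connected and contains a neighborhood of
the axis.
\item[(ii)] If $M>M_*$, the minimizer is unique and has two components at positive
distance.
\item[(iii)] If $M=M_*$, the minimizer is unique and has two components, whose
closures meet exactly at the origin. This is the only singular point in $\Omega$,
and the tangent cone there is the double cone $\{|z|>\alpha|y|\}$ of~\cite{DPW}.
\end{itemize}
\end{theorem}

We do not determine the first dimension in which these phenomena occur, nor do we
claim that the power $k^2$ is optimal.
\medskip

Theorems~\ref{T1} and~\ref{T4} come from one mechanism. We calibrate each sheet by
its own vertical translates, in the spirit of the nonlocal calibrations
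of~\cite{Cab,Pag}. The translates are not sub- or supersolutions, since different
sheets attract each other. However, the calibration identity has a nonnegative
remainder, for which we prove a Hardy inequality whose constant improves with the
dimension, and this absorbs the attraction. That large dimension favors minimality
is familiar for classical cones, for instance from Lawlor's criterion~\cite{Law}.

The stationary cones are found by \emph{maximizing} the perimeter over the
positions of the sheets. The same device is used in~\cite{GNT} for concentric
spheres; we need a version with explicit dependence on $n$ and $k$. The passage
from cones to smooth surfaces follows the scheme of Hardt and Simon~\cite{HS}.

Section~\ref{S2} collects the tools. Theorems~\ref{T1}, \ref{T2}, \ref{T3}
and~\ref{T4} are proved in Sections~\ref{S3}, \ref{S4}, \ref{S5} and~\ref{S6}
respectively. Except in Section~\ref{S5}, the letters $c$ and $C$ denote positive
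constants \emph{depending only on $s$}.

\section{Some auxiliary results}\label{S2}

We will use the following known facts.
\begin{itemize}
\item[(F1)] Minimizers exist in bounded Lipschitz domains and satisfy two-sided
density estimates. We identify them with their measure-theoretic interior.
Sequences of $s$-minimal sets are compact in $L^1_{\rm loc}$, the limits are
$s$-minimal, and the boundaries converge locally in the Hausdorff sense inside
the domain. Blow-ups are $s$-minimal cones. See~\cite{CRS,Lom}.
\item[(F2)] The boundary is smooth near a point at which some blow-up is a
half-space, see~\cite{CRS,BFV}. Hence an axially symmetric $s$-minimal set is smooth
off the axis, since there its blow-ups are cylinders over planar $s$-minimal cones
(\cite[Theorem~10.1]{CRS}), which are half-planes by~\cite{SV}.
\item[(F3)] If $E$, $F$ are $s$-minimal in a bounded Lipschitz domain $O$ and
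$E\setminus O\subset F\setminus O$, then either $E\subset F$, or the data coincide and
$F\subset E$. Indeed, the identity
\[P_s(E\cap F;O)+P_s(E\cup F;O)+2L(E\setminus F,F\setminus E)=P_s(E;O)+P_s(F;O)\]
forces $L(E\setminus F,F\setminus E)=0$. In particular, minimizers with the same
datum are nested, and there are a smallest and a largest one.
\item[(F4)] If $E\subset F$ are $s$-minimal in a ball and have a common boundary
point in it, then $E=F$, see~\cite{DSV}.
\item[(F5)] Let $H_E(q):={\rm p.v.}\int(1-2\chi_E(x))|x-q|^{-n-s}\,dx$. Suppose that
$E$ has an interior tangent ball at $q\in\partial E$ and that its $s$-perimeter cannot
be lowered by adding subsets of some ball centered at $q$. Then $H_E(q)\ge0$,
see~\cite[Theorem~5.1]{CRS}.
\end{itemize}

To keep track of the dimension we use the standard heat kernel representation of
the interaction. Let $p_t$ be the centered Gaussian density with covariance
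$t\,{\rm Id}$ (in the dimension of its argument), let $d\mu:=t^{-1-s/2}dt$, and
\[
K_\eta:=\int_\eta^\infty p_t\,d\mu,\qquad K:=K_0.
\]
Since $K$ is a multiple of $|x|^{-n-s}$, from now on we define $L$, $P_s$ and $H_E$
with the kernel $K$. We write $L_\eta$ and $H_E^\eta$ for their counterparts with the
integrable kernel $K_\eta$. If $(Y_t,Z_t)\in\R^N\times\R$ is a random vector with
density $p_t$, then
\[
H^\eta_E(x)=\int_\eta^\infty\Big(1-2\,\PP\big(x+(Y_t,Z_t)\in E\big)\Big)\,d\mu .
\]
At a boundary point with a tangent ball on one side, $H^\eta_E(x)\to H_E(x)$ as
$\eta\downarrow0$, possibly with an infinite value, as one sees by subtracting the
tangent half-space.

Given $y$, we set $R_t:=|y+Y_t|$. Then $R_t^2$ has mean $|y|^2+Nt$ and variance
$4|y|^2t+2Nt^2$. For $\eps\in(0,\frac1{10}]$ let
\[
\tau=\tau(y):=\frac{\eps|y|^2}{N}.
\]
If $t\in[\tau,2\tau]$, then $R_t^2/|y|^2$ has mean in $[1+\eps,1+2\eps]$ and variance at
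most $9\eps/N$, so that
\begin{equation}\label{conc}
\PP\Big(1+\frac\eps5\le\frac{R_t}{|y|}\le1+2\eps\Big)\ge1-\frac{36}{\eps N}.
\end{equation}
Moreover, if $|y|=N\ge4$, then for all $t>0$
\begin{equation}\label{mom}
\big(\EE|R_t-N|^4\big)^{1/4}\le C(\sqrt t+t)\qquad\mbox{and}\qquad \EE\,(N/R_t)^2\le1 .
\end{equation}
The first bound follows from $|R_t-N|\le(2|y\cdot Y_t|+|Y_t|^2)/N$, and the second
from the superharmonicity of $|y|^{-2}$.

We next record the calibration identity.

\begin{lemma}\label{Lid}
Let $X\subset\R^n$, let $d:X\to(0,\infty)$ be measurable with negligible level sets,
and let $W\subset X$ be bounded. Define $G_x:=\{x'\in X: d(x')>d(x)\}$ and
\[
h_\eta(x):=H^\eta_{G_x}(x),\qquad
\cQ_\eta(W):=\int_W\int_{X\setminus W}\chi_{\{d(x')<d(x)\}}\,K_\eta(x-x')\,dx'\,dx .
\]
Then, for every $\eta>0$,
\[
L_\eta(W,X\setminus W)-L_\eta(W,X^c)=2\cQ_\eta(W)-\int_Wh_\eta\,dx.
\]
\end{lemma}

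\begin{proof}
We have
\[
-h_\eta(x)=\int_X{\rm sign}\big(d(x')-d(x)\big)K_\eta(x-x')\,dx'-\int_{X^c}K_\eta(x-x')\,dx'.
\]
Integrate over $W$. The contribution of $W\times W$ vanishes by antisymmetry, and on
$W\times(X\setminus W)$ the sign equals $1-2\chi_{\{d(x')<d(x)\}}$ almost everywhere.
\end{proof}

For $\eta=0$ the left hand side is the change of $s$-perimeter caused by removing
$W$ from $X$. The remainder $\cQ:=\cQ_0$ is controlled from below by the following
Hardy inequality.

\begin{lemma}\label{Lhardy}
Let $\eps\in(0,\frac1{10}]$ and $\eps N\ge100$. Let $u:\R^N\to\R$ be measurable, with
\begin{equation}\label{incr}
|u(y')-u(y)|\le20\sqrt{\tau(y)}\qquad\mbox{whenever }\ |y|\le|y'|\le(1+2\eps)|y|,
\end{equation}
and let $b:\R^N\to[0,\infty]$ be radial and nondecreasing. Let $d(y,z)$ be either
$z-u(y)$ or $u(y)-z$, and $S:=\{0<d(y,z)<b(y)\}$. Then, for every bounded $W\subset S$,
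\[
\int_W\int_{S\setminus W}\chi_{\{d(x')<d(x)\}}\,K(x-x')\,dx'\,dx
\ge c\int_W\tau^{-s/2}\min\Big\{\frac{d}{\sqrt\tau},1\Big\}\,dx .
\]
\end{lemma}

\begin{proof}
We keep only jumps which move away from the axis. Let
\[
q(y,y'):=\chi_{\{1+\eps/5\le|y'|/|y|\le1+2\eps\}}\ \frac1{\tau(y)}\int_{\tau(y)}^{2\tau(y)}p_t(y'-y)\,dt .
\]
This kernel is rotation invariant and homogeneous of degree $-N$. Hence
$q_0:=\int q(y,y')\,dy'$ does not depend on $y$, and $q_0\ge1/2$ by~\eqref{conc}.
Using polar coordinates and inverting the radial variable,
\begin{equation}\label{dual}
\int q(y,y')\,\frac{|y'|^{1+s}}{|y|^{1+s}}\,dy=\int q(e_1,v)\,|v|^{1+s-N}dv
\le\Big(1+\frac\eps5\Big)^{2-N}q_0\le\frac{q_0}4 .
\end{equation}
For $x\in S$, set $m(x):=\min\{d(x),\sqrt{\tau(y)}\}$ and
\[
j(x,x'):=\tau(y)^{-\frac{1+s}2}\,q(y,y')\,\chi_{\{0<d(x)-d(x')<m(x)/2\}} .
\]
If $j(x,x')>0$, then $x'\in S$, since $b(y')\ge b(y)$, and
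$|z-z'|\le21\sqrt{\tau(y)}$. Keeping only $t\in[\tau,2\tau]$ in the definition of
$K$, we get $K(x-x')\ge c\,j(x,x')$. Also,
\[
\int_S j(x,x')\,dx'=\frac{q_0}2\,\tau(y)^{-\frac{1+s}2}m(x)=:\gamma(x).
\]
On the other hand, $j(x,x')>0$ implies $0<d(x)-d(x')<m(x')$. Therefore~\eqref{dual}
gives $\int_Sj(x,x')\,dx\le\gamma(x')/2$. Since $\gamma\le\tau^{-s/2}$ is integrable
on $W$,
\[
\int_W\int_{S\setminus W}j=\int_W\gamma-\int_W\int_Wj\ge\frac12\int_W\gamma . \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

We say that the cone in~\eqref{cone} is stationary if $H_\cC=0$ on
$\partial\cC\setminus\{0\}$. Theorem~\ref{T1} is the combination of the next two results.

\begin{proposition}\label{Pmin}
There exists $\Lambda>0$, depending only on $s$, with the following property. Let
$k\ge2$ and let the cone $\cC$ in~\eqref{cone} be stationary, with $|a_i|\le1$ and
$a_{i+1}-a_i\ge\Lambda/N$ for all $i$. Then in every ball $\cC$ is the unique
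minimizer for its own exterior datum.
\end{proposition}

\begin{proposition}\label{Pex}
If $k\ge2$ and $N\ge Ck^2$, there is a stationary cone of the form~\eqref{cone} with
$|a_i|\le1$ and $a_{i+1}-a_i\ge c/(k\sqrt N)$ for all $i$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{Pmin}]
We take $\Lambda\ge2000$, so that $N\ge\Lambda/2\ge1000$. Let $X$ be either $\cC$ or
$\R^n\setminus\overline\cC$, and
\[
\delta(x):=\min_i\big|z-a_i|y|\big|,\qquad
\omega(x):=\Big(\frac N{|y|}\Big)^s\min\Big\{\frac{N\delta(x)}{|y|},1\Big\}.
\]
We will show that, for every bounded $W\subset X$,
\begin{equation}\label{goal}
L(W,X\setminus W)-L(W,X^c)\ge c\int_W\omega\,dx .
\end{equation}
This suffices. Indeed, for a competitor $F$, the difference between the
$s$-perimeters of $F$ and $\cC$ is the sum of the left hand sides of~\eqref{goal} for
$W=\cC\setminus F$ and $W=F\setminus\cC$, plus $2L(\cC\setminus F,F\setminus\cC)$.

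Given $\theta\in[\frac13,\frac23]$, let $b_i:=a_i+\theta(a_{i+1}-a_i)$ for $1\le i<k$,
with $b_0:=-\infty$ and $b_k:=+\infty$. Up to a null set, $X$ is the union of
\[
S_i:=X\cap\{b_{i-1}|y|<z<b_i|y|\},\qquad\mbox{on which we define}\quad d(x):=\big|z-a_i|y|\big| .
\]
With $\eps:=100/N$ we have $\sqrt\tau=10|y|/N$, and $u(y):=a_i|y|$ satisfies~\eqref{incr}.
Applying Lemma~\ref{Lhardy} in each $S_i$, and using that $d\ge\delta$,
\begin{equation}\label{gain}
\cQ(W)\ge c\int_W\omega\,dx .
\end{equation}

For $x\in S_i$ let $\bar x:=(y,a_i|y|)$ and $\cZ_x:=(X+x-\bar x)\setminus G_x$. Comparing
$G_x$ with this translate of $X$,
\[
h_\eta(x)\le H^\eta_X(\bar x)+2e(x),\qquad\mbox{where}\quad
e(x):=\int_0^\infty\PP\big(x+(Y_t,Z_t)\in\cZ_x\big)\,d\mu .
\]
The term $H^\eta_X(\bar x)$ tends to $0$ with $\eta$ by stationarity. By smoothness
and homogeneity it is bounded by a multiple of $|y|^{-s}$, uniformly in $\eta$. Since
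$L(W,X^c)<\infty$, Lemma~\ref{Lid} yields
\begin{equation}\label{pre}
L(W,X\setminus W)-L(W,X^c)\ge2\cQ(W)-2\int_We\,dx .
\end{equation}
We claim that
\begin{equation}\label{err}
\int_{1/3}^{2/3}e(x)\,d\theta\le C\Lambda^{-s/2}\,\omega(x).
\end{equation}
Given this, \eqref{goal} follows by averaging~\eqref{pre} in $\theta$,
using~\eqref{gain} and taking $\Lambda$ large.

To prove~\eqref{err}, by scaling and reflection we may suppose that $|y|=N$ and
$x=\bar x+de_n$, where $d=d(x)$. Let
\[
g:=\min\Big\{\Lambda,\ \min_{1\le l<k}|z-b_lN|\Big\}.
\]
We observe that
\begin{equation}\label{far}
|z'-z|+\big||y'|-N\big|\ge g\qquad\mbox{for all }x'\in\cZ_x .
\end{equation}
Indeed, if the inequality fails then, the slopes being at most $1$, we have
$z'<b_i|y'|$ and (if $i>1$) $z'-d>a_{i-1}|y'|$. If moreover $x'-de_n\in X$, this point
must lie above the $i$th sheet. Thus $a_i|y'|+d<z'<b_i|y'|$, and so $x'\in G_x$.

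By~\eqref{far} and~\eqref{mom},
\[
e(x)\le C\int_0^\infty\min\Big\{1,\frac{t+t^2}{g^2}\Big\}\,d\mu\le C\big(g^{-s}+g^{-s/2}\big).
\]
As $\theta$ varies, at most one of the points $b_lN$ comes within distance less than
$\Lambda/3$ of $z$, and it moves with constant speed at least $\Lambda$. Since $s<1$, the
integral in $\theta$ of the right hand side is at most $C\Lambda^{-s/2}$. This
proves~\eqref{err} when $\delta(x)\ge1$.

Suppose now that $\delta(x)<1$. Then $d=\delta(x)$ and $g\ge\Lambda/4$, and we have to
gain a factor $d$. Notice that $\cZ_x\subset\{\delta\le d\}$ up to a null set: if
$x'\in\cZ_x$, either a sheet passes between $x'-de_n$ and $x'$, or $x'\in X$ and
$d(x')\le d$. Hence the vertical slice of $\cZ_x$ over $y'$ is covered by intervals of
length $2d$ whose centers are at least $|y'|/N$ apart. As $p_{2t}$ is unimodal, the
integral of $p_{2t}(\cdot-z)$ over this slice is at most $Cd\,(t^{-1/2}+N/|y'|)$.
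Moreover, by~\eqref{far}, on the slice we have
\[
p_t(z'-z)\le\sqrt2\,e^{-\beta(|y'|)^2/(4t)}\,p_{2t}(z'-z),\qquad\mbox{with}\quad \beta(r):=(g-|r-N|)^+ .
\]
By~\eqref{mom},
\[
\EE\,e^{-\beta(R_t)^2/(2t)}\le e^{-g^2/(8t)}+\PP\big(|R_t-N|>g/2\big)\le C\,\frac{t^2+t^4}{g^4}.
\]
The Cauchy--Schwarz inequality and the second bound in~\eqref{mom} now give
\[
e(x)\le Cd\int_0^\infty\big(1+t^{-1/2}\big)\min\Big\{1,\frac{t+t^2}{g^2}\Big\}\,d\mu\le Cd\,g^{-s/2},
\]
which completes the proof of~\eqref{err}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pex}]
To $A\subset\R$ we associate the cone $\widehat A:=\{Nz/|y|\in A\}$. Fix $y$ with
$|y|=N$ and define, for $\zeta\in\R$,
\[
\zeta_t:=\frac{N(\zeta+Z_t)}{R_t},\qquad
V_A(\zeta):=\Big(1+\frac{\zeta^2}{N^2}\Big)^{-\frac{n-s}2}\int_0^\infty\PP(\zeta_t\notin A)\,d\mu,
\qquad J(A):=\int_AV_A\,d\zeta .
\]
In polar coordinates one sees that $J(A)$ is a constant multiple of
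\[
\int_{S^{n-1}\cap\widehat A}\int_{S^{n-1}\setminus\widehat A}\kappa(\xi,\xi')\,d\xi'\,d\xi,
\qquad\kappa(\xi,\xi'):=\int_0^\infty K(\xi-r\xi')\,r^{n-1}dr .
\]
The kernel $\kappa$ depends only on $|\xi-\xi'|$, and in particular it is symmetric.
Consequently,
\begin{equation}\label{tog1}
|J(A\triangle I)-J(A)|\le J(I),
\end{equation}
and, if $I\subset I'$ with $I'$ contained in $A$ or in $A^c$,
\begin{equation}\label{tog2}
J(A\triangle I)-J(A)\ge J(I)-2\int_IV_{I'}\,d\zeta .
\end{equation}

We first estimate $J$ on intervals. Let $0<r\le\sqrt N$. If $R_t\ge N/2$, then
$|\zeta_t-\zeta|\le2|Z_t|+2|\zeta||R_t-N|/N$. Thus, by~\eqref{mom} for $t\le N$, and
trivially for $t\ge N$,
\[
\PP(|\zeta_t-\zeta|\ge r)\le C\Big(1+\frac{\zeta^2}N\Big)\frac t{r^2}.
\]
For $|\zeta|\le N$ the weight in the definition of $V_A$ is at most $e^{-\zeta^2/(4N)}$, so
\begin{equation}\label{Vup}
V_A(\zeta)\le Ce^{-\zeta^2/(8N)}r^{-s}\qquad\mbox{if }|\zeta|\le N\mbox{ and }(\zeta-r,\zeta+r)\subset A .
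\end{equation}
If $I$ is an interval of length $\ell\le\sqrt N$ and $t\ge\ell^2$, conditioning on $Y_t$ gives
\[
\PP(\zeta_t\in I)\le\frac{\ell\,\EE R_t}{N\sqrt{2\pi t}}\le\frac{\ell\sqrt{1+t/N}}{\sqrt{2\pi t}}\le\frac1{\sqrt\pi}.
\]
The weight is at least $1/e$ for $|\zeta|\le\sqrt N$. We conclude that, for such intervals,
\begin{equation}\label{JI}
J(I)\le C\ell^{1-s}\ \mbox{ if }I\subset[-N,N],\qquad
J(I)\ge c\,\ell^{1-s}\ \mbox{ if }I\subset[-\sqrt N,\sqrt N].
\end{equation}

Now we maximize $J(A)$ among the sets $A=\{\zeta:\prod_i(\zeta-\zeta_i)>0\}$ with
$-N\le\zeta_1\le\dots\le\zeta_k\le N$. By~\eqref{tog1} and~\eqref{JI} this is a continuous
function on a compact set, so a maximizer exists. We set $a_i:=\zeta_i/N$.

Let $\sigma:=\sqrt N/k\ge1$. Any configuration of at most $k$ points leaves free an open
interval $I'\subset[-\sqrt N,\sqrt N]$ of length $\sigma$. Add to the configuration the
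endpoints of the concentric interval $I$ of length $\lambda\sigma$. By~\eqref{tog2},
\eqref{Vup} and~\eqref{JI}, this increases $J$ by at least
\[
c(\lambda\sigma)^{1-s}-C\lambda\sigma^{1-s}\ge c_0\,\sigma^{1-s},
\]
for suitably small $\lambda,c_0>0$ depending only on $s$. In the maximizer we can delete
$\zeta_i$ and $\zeta_{i+1}$ and then add two points in this way. Hence, by~\eqref{tog1},
\begin{equation}\label{exch}
J\big((\zeta_i,\zeta_{i+1})\big)\ge c_0\,\sigma^{1-s}\qquad\mbox{for }1\le i<k.
\end{equation}
Together with~\eqref{JI}, this gives $\zeta_{i+1}-\zeta_i\ge c\sigma$, which is the desired
separation.

Since the $\zeta_i$ are distinct, the first variation formula applies: if $\zeta_i$ is
moved so as to enlarge $\cC=\widehat A$, the derivative of $J$ is a positive multiple of
$H_\cC$ on the $i$th sheet. (To check this, cut off $\kappa$ near the diagonal and
differentiate. After subtracting the tangent half-space, which is a cone, the
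derivatives converge locally uniformly as the cut-off is removed.) It thus only remains
to show that $\zeta_k<N$ and, symmetrically, $\zeta_1>-N$.

Suppose that $\zeta_k=N$. If $\zeta_{k-1}>N/2$, then~\eqref{Vup} gives
$J((\zeta_{k-1},\zeta_k))\le CNe^{-N/32}$, against~\eqref{exch} for large $N$. Hence
$\cC\subset\{z>|y|\}\cup\{z<|y|/2\}$. At $x=(y,N)$, by~\eqref{mom},
\[
H_\cC(x)\ge\int_0^\infty\big(1-2\,\PP(Z_t>R_t-N)\big)\,d\mu-C\int_0^\infty\min\Big\{1,\frac{t+t^2}{N^2}\Big\}\,d\mu .
\]
The first integrand is nonnegative because $\{z>|y|\}$ is convex. It has a positive
limit as $N\to\infty$, since $R_t-N$ tends in law to a Gaussian with mean $t/2$. By
Fatou's lemma, $H_\cC(x)\ge c-CN^{-s/2}>0$ for $N\ge C$. Lowering $\zeta_k$ would then
increase $J$, which is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S4}

Let $\cC$ be the cone with $2k$ sheets given by Propositions~\ref{Pmin} and~\ref{Pex}. It
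contains the axis minus the origin, and $\R^n\setminus\overline\cC$ consists of $k$
conical bands. Let $\cC_j$ be the union of the images of $\cC$ under the rotations at
distance at most $1/j$ from the identity, and let $E_j$ be the largest minimizer in
$B_1$ with datum $\cC_j$. Both $\cC_j$ and $E_j$ are axially symmetric. By (F3), $E_j$
contains each of the rotated cones, so $E_j\supset\cC_j$.

We claim that
\begin{equation}\label{star}
\lambda E_j\subset E_j\qquad\mbox{for all }\lambda\in(0,1).
\end{equation}
Indeed, both sets are $s$-minimal in $B_\lambda$, and outside this ball
$\lambda E_j=\cC_j\subset E_j$. By (F3), either~\eqref{star} holds or the two sets agree
outside $B_\lambda$. In the latter case $\lambda E_j$ is also a minimizer in $B_1$,
and~\eqref{star} follows from the maximality of $E_j$.

By (F4) we have $0\notin\partial E_j$, so $0\in E_j$ and
$r_j:={\rm dist}(0,\partial E_j)>0$. By the uniqueness in Proposition~\ref{Pmin},
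$E_j\to\cC$, and so $r_j\to0$. A subsequence of $E_j/r_j$ converges to an entire, axially
symmetric $s$-minimal set $E$ such that
\[
E\supset\cC\cup B_1,\qquad\partial E\cap\partial B_1\neq\varnothing,\qquad
\lambda E\subset E\ \mbox{ for all }\lambda\in(0,1).
\]
In particular $E$ is connected and contains the axis, and $\partial E$ is smooth by (F2).

As $\lambda\downarrow0$, the sets $\lambda E$ decrease to an $s$-minimal set which contains
$\cC$ and has the origin on its boundary. By (F4) this set is $\cC$. Hence, by (F1), all
large dilations of a compact subset of a band lie in $\R^n\setminus\overline E$. The latter
set is also mapped into itself by dilations of ratio larger than $1$. So it has exactly
one component in each band, and this component is unbounded.

Thus $\R^n\setminus\partial E$ has $k+1$ components, all unbounded. By the Jordan--Brouwer
theorem, $\partial E$ has exactly $k$ components and none of them is compact. Each one is
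obtained by rotating a smooth noncompact curve which avoids the axis, and is therefore
diffeomorphic to $S^{n-2}\times\R$. \qed

\section{Proof of Theorem~\ref{T3}}\label{S5}

In this section the constants may depend on $n$ too. We assume $\partial E\ne\varnothing$
and denote by $\#$ the number of components. The closed sets $\overline E$ and $E^c$ cover
$\R^n$ and meet in $\partial E$. The Mayer--Vietoris sequence in \v Cech cohomology gives
\begin{equation}\label{MV}
\#\partial E=\#\overline E+\#E^c-1,
\end{equation}
whenever the right hand side is finite. Recall that $E^c$ is the closure of the
$s$-minimal set $\R^n\setminus\overline E$.

\begin{proof}[Proof of {\rm(i)}]
We prove a density estimate for separate pieces of $E$: if $E=A\cup A'$ with
$\overline A\cap\overline{A'}=\varnothing$, then
\begin{equation}\label{dens}
|A\cap B_R(x_0)|\ge cR^n\qquad\mbox{for all }x_0\in A,\ R>0 .
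\end{equation}
If $\overline E$ has at least $m$ components, it splits into $m$ disjoint nonempty closed
sets. Letting $R\to\infty$ in~\eqref{dens} then gives $m\le|B_1|/c$. The same holds for
$E^c$, so (i) follows from~\eqref{MV}.

To prove~\eqref{dens}, let $x_0=0$, $A_r:=A\cap B_r$, $v(r):=|A_r|$ and $p(r):=P_s(A_r)$. The
function $p$ is finite. It is nondecreasing, since intersection with a convex set does not
increase $P_s$, see~\cite[Lemma~B.1]{FFMMM}.

We use the localized translations of~\cite{SV,CSV}, but apply them to $A$ alone. Let $r<R$
and $\varphi\in C_c^\infty(B_R)$, with $\varphi=1$ in $B_r$ and $|\nabla\varphi|\le2/(R-r)$.
Set $\Psi_t(x):=x+t\varphi(x)e_i$ and $U:=K*\chi_{E\setminus A_R}$. For small $t$, the set
$\Psi_t(A_R)$ is disjoint from $E\setminus A_R$. Their union is a competitor for $E$ whose
energy is, up to an additive constant,
\[
P_s\big(\Psi_t(A_R)\big)-2\int_{A_R}U(x+t\varphi e_i)\,(1+t\partial_i\varphi)\,dx .
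\]
After changing variables, the second derivative in $t$ of the first term is seen to be at
most $C(R-r)^{-2}p(R)$. The second derivative of the whole expression is nonnegative at
$t=0$. Summing over $i$,
\[
\int_{A_R}\big(\varphi^2\Delta U+2\varphi\nabla\varphi\cdot\nabla U\big)\,dx\le C(R-r)^{-2}p(R).
\]
Now $\Delta K=(n+s)(2+s)K/|x|^2$, whence $|\nabla U|^2\le CU\Delta U$, and
$\int_{A_R}U\le p(R)$. So the mixed term can be absorbed, and
\[
\int_{A_r}\int_{A'}\frac{K(x-x')}{|x-x'|^2}\,dx'\,dx\le C(R-r)^{-2}p(R).
\]
Distinguishing whether $|x-x'|$ is smaller or larger than $\delta>0$, we deduce
\[
L(A_r,A')\le C\delta^2(R-r)^{-2}p(R)+C\delta^{-s}v(r).
\]
On the other hand, comparing $E$ with $E\setminus A_r$,
\[
p(r)\le2L(A_r,E\setminus A_r)\le2L(A_r,A')+C\int_{A_r}(r-|x|)^{-s}dx .
\]
We average these two estimates over the radii between $r$ and $(r+R)/2$, with $\delta$ a
small multiple of $R-r$. This gives $p(r)\le\frac12p(R)+C(R-r)^{-s}v(R)$ for all $r<R$. The
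usual iteration lemma removes the term $\frac12p(R)$, and the fractional isoperimetric
inequality yields
\[
v(r)^{\frac{n-s}n}\le C(R-r)^{-s}v(R)\qquad\mbox{for all }r<R.
\]
Iterating along the radii $(1+2^{-j})R/2$, we find $v(R/2)=0$ if $R^{-n}v(R)$ is small
enough. This is impossible as $0\in A$, and~\eqref{dens} follows.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
By~\cite{ADM,CV}, if $s_j\uparrow1$ and $E_j$ are entire $s_j$-minimal sets, a subsequence
converges in $L^1_{\rm loc}$ to an entire perimeter minimizer $F$, which we take open. By
the uniform density estimates in~\cite{CV}, each compact subset of $F$ lies in $E_j$ for
large $j$. If $F\neq\varnothing$, it contains arbitrarily large balls, as one sees by
blowing down. It is also connected, since the regular part of $\partial F$ is connected
by~\cite[Theorem~1]{BG} and, unless $F=\R^n$, every component of $F$ has a regular boundary point.

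Arguing by contradiction, we therefore find $T>0$ and $s_0<1$ such that, for $s>s_0$, every
entire $s$-minimal set $E$ has these two properties at all scales $r>0$:
\begin{itemize}
\item[(a)] if $B_r(x)\subset E$, then $B_{2r}(x')\subset E$ for some $x'$ with $|x-x'|\le Tr$;
\item[(b)] if $B_r(x)\cup B_r(x')\subset E$ and $|x-x'|\le(2T+1)r$, then $x$ and $x'$ are in
the same component of $E$.
\end{itemize}
Take two balls $B_r(x_0),B_r(x_0')\subset E$. By (a) and (b), there are balls
$B_{2^jr}(x_j)$ in the component of $x_0$ with $|x_j-x_0|\le T2^jr$, and similarly for
$x_0'$. For large $j$ we have $|x_j-x_j'|\le(2T+1)2^jr$, so the two components coincide by
(b). Hence $E$ is connected. The same holds for $\R^n\setminus\overline E$, and then for
$\partial E$ by~\eqref{MV}.
\end{proof}

\section{Proof of Theorem~\ref{T4}}\label{S6}

Let $E$ be a minimizer of width $M$ and $D:=\R^n\setminus\overline E$. We have
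$E\supset E_0$, see~\cite[(2.1)]{DOV}. So the minimizers are the same as those in
$\Omega\cap\{|z|<T\}$ with datum $E_0$, for any $T>M$, and (F1) and (F3) apply. In
particular, the sets $D$ increase with $M$.

We first note that
\begin{equation}\label{struct}
D=\{|z|<u(|y|)\},\qquad\mbox{with $u$ nondecreasing and $u=M$ on $(1,\infty)$}.
\end{equation}
Indeed, by the Riesz rearrangement inequality on each pair of vertical lines, replacing the
vertical slices of $D$ by centered intervals does not increase the energy. Also, with
$V:=E\setminus E_0$, the energy equals $P_s(V)-2L(V,E_0)$ plus a constant, and $L(V,E_0)$
depends only on the measures of the horizontal slices of $V$. So replacing these slices by
centered balls does not increase the energy either. Both operations produce a minimizer
with the same $|V|$, which must be $E$ itself since minimizers are nested. This
proves~\eqref{struct}. We take $u$ left-continuous, with $u(0):=u(0^+)$, and we also write
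$u(y)$ for $u(|y|)$.

To apply Lemma~\ref{Lhardy} we need two estimates on $u$ which are uniform in the dimension.

\begin{lemma}\label{Lnd}
If $u>0$ on $(0,\infty)$, then $u(r)\ge cr/\sqrt N$ for all $r\in(0,1]$.
\end{lemma}

\begin{proof}
Dilate the whole problem so that $r=\sqrt N$, write $\rho:=|y|^2/N$, and suppose that
$u(r)\le\delta$ with $\delta$ small. Since $0\in\overline D$, the maximum of $z-4\delta\rho$
on $\overline D\cap\{\rho\le1/2\}$ is nonnegative. It is attained at some
$q=(y,z)\in\partial D$ with $\rho\le1/4$. There $E$ has an interior tangent ball, so
$H_D(q)\le0$ by (F5).

Let $f(t):=\PP(q+(Y_t,Z_t)\in D)$. For $t\le1$ we have $\PP(R_t^2/N>1/2)\le Ct$. Outside this
event, $D$ lies below the touching paraboloid and within $\{|z|\le\delta\}$. Since the
density of $Z_t$ is at most $(2\pi t)^{-1/2}$, we get
\[
f(t)\le Ct+\PP\Big(Z_t\le\frac{8\delta\,y\cdot Y_t+4\delta|Y_t|^2}{N}\Big)\le\frac12+C\sqrt t
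\qquad\mbox{and}\qquad f(t)\le Ct+\frac\delta{\sqrt t}.
\]
Thus $1-2f\ge-C\min\{\sqrt t,1\}$ for all $t$, and $1-2f\ge1/2$ for $64\delta^2\le t\le c$.
Therefore $0\ge H_D(q)\ge c\delta^{-s}-C$, which is false for small $\delta$.
\end{proof}

\begin{lemma}\label{Linc}
There exists $\eps_0\in(0,\frac1{100})$, depending only on $s$, such that if $\eps\le\eps_0$,
$N\ge\eps^{-2}$ and $u(0)>0$, then
\begin{equation}\label{inc2}
u\big((1+2\eps)r\big)-u(r)\le4r\sqrt{\eps/N}\qquad\mbox{for all }r>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $a:=(\eps N)^{-1/2}$, so that the right hand side is $4\eps ar$, and suppose
that~\eqref{inc2} fails at $r_1$. On $[(1+2\eps)r_1,(1+4\eps)r_1]$ the lower semicontinuous
function $u(r)-ar$ is then larger than at $r_1$. Hence its minimum on $[0,(1+4\eps)r_1]$ is
attained at some $r_2<(1+2\eps)r_1$. Since $u>u(r_2)$ to the right of $r_2$, we have $r_2\le1$
and $u(r_2)<M$.

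Let $q:=(y,u(r_2))\in\partial D$, with $|y|=r_2$. Near $q$, the set $D$ contains the subgraph
of $u(r_2)+a(|\cdot|-r_2)$, and $E$ is contained in $\Omega$. So (F5) applies to $D$, even if
$r_2=1$, and gives $H_D(q)\ge0$. In particular $r_2>0$, because otherwise the conical vertex
would give $H_D(q)=-\infty$.

Dilate so that $r_2=\sqrt N$. Then $u(r_2)\ge c$ by Lemma~\ref{Lnd}. Since
$(1+\eps)r_2\le(1+4\eps)r_1$ and $u$ is nondecreasing,
\[
u(r)\ge u(r_2)+\min\{a(r-r_2),\sqrt\eps\}\qquad\mbox{for all }r\ge0.
\]
Consequently,
\[
f(t):=\PP\big(q+(Y_t,Z_t)\in D\big)\ge\PP\big(Z_t<\min\{a(R_t-r_2),\sqrt\eps\}\big)-\PP(Z_t\le-c).
\]
We have $R_t-r_2\ge Y_t\cdot y/|y|$ and $\PP(aY_t\cdot y/|y|>\sqrt\eps)\le a^2t/\eps\le t$. So
$f(t)\ge\frac12-Ct$ for all $t$. For $t\in[\eps,2\eps]$, by~\eqref{conc} and the independence
of $Y_t$ and $Z_t$,
\[
f(t)\ge(1-36\eps)\,\PP\big(Z_t<\sqrt\eps/5\big)-C\eps\ge\frac12+c,
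\]
if $\eps_0$ is small. Hence $0\le H_D(q)\le C-c\eps^{-s/2}$, which is false for small $\eps_0$.
\end{proof}

These estimates imply uniqueness.

\begin{lemma}\label{Luniq}
There exists $\eps\in(0,\eps_0]$, depending only on $s$, with the following property. If
$N\ge\eps^{-2}$, $u>0$ on $(0,\infty)$ and~\eqref{inc2} holds, then no other minimizer of
width $M$ contains $E$.
\end{lemma}

\begin{proof}
By~\eqref{struct}, the exterior of such a minimizer is $\{|z|<u-w\}$ with $0\le w\le u$ and
$w=0$ for $|y|>1$. Being a difference of bounded monotone radial functions, $w$ is in
$BV(\R^N)\subset W^{s,1}(\R^N)$. We have to show that the finite quantity
\[
\cR:=\int_{\R^N}w^2u^{-1-s}\,dy
\]
vanishes. We use Lemma~\ref{Lid} with $X:=D$, $d:=u(y)-|z|$ and
$W_\theta:=\{x\in D: d(x)<\theta w(y)\}$, for $\theta\in(0,1]$.

Let $x=(y,u(y)-d)$ with $0<d<u(y)$. Up to a null set, $G_x=\{|z'|<u(y')-d\}$ is obtained by
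translating the subgraph $\Sigma:=\{z'<u(y')\}$ downwards by $d$ and removing
$\{z'<-|u(y')-d|\}$. Therefore $h_\eta(x)=H^\eta_\Sigma(y,u(y))+T_\eta(y,d)$, where
\[
T_\eta(y,d):=2\int_\eta^\infty\PP\big(Z_t>u(y)-d+|u(y+Y_t)-d|\big)\,d\mu .
\]
The first term does not depend on $d$, while
\[
|\partial_dT_\eta(y,d)|\le4\int_0^\infty p_t(u(y)-d)\,d\mu=C\,(u(y)-d)^{-1-s}.
\]
Moreover $\int_0^v\big((u-d)^{-s}-u^{-s}\big)\,{\rm d}d\le Cv^2u^{-1-s}$ for $0\le v\le u$. Using
also the symmetry in $z$, we find a number $A_\eta$, independent of $\theta$, such that
\[
\Big|\int_{W_\theta}h_\eta\,dx-\theta A_\eta\Big|\le C\theta^2\cR .
\]
Let $\Delta(\theta):=L(W_\theta,D\setminus W_\theta)-L(W_\theta,D^c)$. We apply
Lemma~\ref{Lid} to $W_1$ and to $W_\theta$, eliminate $A_\eta$ and let $\eta\downarrow0$. This gives
\begin{equation}\label{elim}
2\cQ(W_1)\le\Delta(1)-\frac{\Delta(\theta)}\theta+\frac{2\cQ(W_\theta)}\theta+C\cR .
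\end{equation}
By minimality, $\Delta(1)=0$ and $\Delta(\theta)\ge0$. The pairs contributing to
$\cQ(W_\theta)$ satisfy $\theta w(y')\le d(x')<d(x)<\theta w(y)$. Integrating first in $z$ and $z'$,
\[
\frac{\cQ(W_\theta)}\theta\le C\int_0^\infty\!\!\iint p_t(y-y')\,|w(y)-w(y')|\,
\min\Big\{1,\frac{\theta|w(y)-w(y')|}{\sqrt t}\Big\}\,dy\,dy'\,d\mu .
\]
Since $w\in W^{s,1}(\R^N)$, this is finite, and it tends to $0$ with $\theta$ by dominated
convergence. Thus~\eqref{elim} yields $\cQ(W_1)\le C\cR$, with $C$ independent of $\eps$.

On the other hand, \eqref{inc2} allows us to use Lemma~\ref{Lhardy} in $S=\{0<z<u(y)\}$, with
$b=u$. By Lemma~\ref{Lnd}, for $|y|\le1$ and small $\eps$ we have $\tau\le C\eps u^2\le u^2$. Hence
\[
\cQ(W_1)\ge c\int_{\R^N}\tau^{-s/2}\,w\min\Big\{\frac w{\sqrt\tau},1\Big\}\,dy
\ge c\int_{\R^N}\tau^{-s/2}\,\frac{w^2}u\,dy\ge c\,\eps^{-s/2}\,\cR .
\]
For small $\eps$ the two bounds force $\cR=0$.
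\end{proof}

We now complete the proof of Theorem~\ref{T4}. Fix $\eps$ as in Lemma~\ref{Luniq} and let
$N\ge\eps^{-2}$. Consider the set of widths for which some minimizer has $0\in\overline D$,
that is, $u>0$ on $(0,\infty)$. If $u$ vanishes near $0$, then $E$ contains a neighborhood of
the axis and is connected. So this set of widths is nonempty, by~\cite[Theorem~1.2]{DOV}. It
is a half-line by (F3), it is bounded below by $c/\sqrt N$ by Lemma~\ref{Lnd}, and it is closed
by (F1). We call it $[M_*,\infty)$, and (i) follows.

Let $D_*$ correspond to a minimizer of width $M_*$ with $0\in\overline{D_*}$. If $M>M_*$, every
minimizer has $D\supsetneq D_*$. By (F4), $0\in D$, that is $u(0)>0$. Since minimizers are
nested, Lemmas~\ref{Linc} and~\ref{Luniq} give (ii).

As $M\downarrow M_*$, these minimizers converge to a minimizer of width $M_*$, which is the
smallest one by (F3). Its profile $u$ is positive on $(0,\infty)$ and inherits~\eqref{inc2}. By
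Lemma~\ref{Luniq}, it is the only minimizer of width $M_*$. It is therefore also the limit of
the minimizers with $M\uparrow M_*$. These contain the origin, so $u(0)=0$ by (F1).
Summing~\eqref{inc2} along a geometric sequence and recalling Lemma~\ref{Lnd}, we obtain
\[
\frac{cr}{\sqrt N}\le u(r)\le\frac{Cr}{\sqrt N}\quad\mbox{for }r\in(0,1],
\qquad\mbox{and}\qquad M_*=u(1+2\eps)\le\frac C{\sqrt N}.
\]
Hence the two components touch only at the origin, and the boundary is smooth elsewhere in
$\Omega$ by (F2). Every blow-up at the origin is an $s$-minimal cone $\{|z|>\alpha|y|\}$ with
$0<\alpha<\infty$. By~\cite{DPW} exactly one cone of this form is stationary. This proves (iii). \qed

\end{document}
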